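\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\Kc{\mathcal K}
\newcommand\Dc{\mathcal D}
\newcommand\Lc{\mathcal L}
\newcommand\eps{\epsilon}

\title{Entire minimal graphs between two parallel hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surface system, entire graph, Liouville theorem, half-space theorem, bounded harmonic function, lacunary series}
\subjclass[2020]{Primary 53A10. Secondary 30B10, 35B53, 35J47, 53C42}

\begin{document}

\begin{abstract}
For all $n\ge 3$ and $m\ge 4$, we construct an entire solution $\R^n\to\R^m$ of the minimal surface system whose graph lies between two parallel hyperplanes but in no hyperplane. The solution has linear growth and its gradient has polynomial growth. The bounded harmonic functions on its graph form a space of infinite dimension. Thus the Liouville theorems of Bombieri, De Giorgi, and Miranda and of Bombieri and Giusti do not carry over to a component of a solution, or to a harmonic function on its graph, in higher codimension. The condition $n\ge3$ is optimal.
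\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

\noindent
Bernstein's theorem for entire minimal graphs of codimension one breaks down in dimension eight \cite{BDG}, whereas Liouville's theorem holds for them in every dimension. Since the work of Lawson and Osserman \cite{LO}, a basic problem has been to decide which parts of this theory survive in higher codimension. The following Liouville theorems are known. Here, $u=(u_1,\ldots,u_m)\colon\R^n\to\R^m$ is a smooth map whose graph $\Sigma_u\subset\R^{n+m}$ is minimal.
\begin{itemize}
\item If $m=1$ and $u$ is bounded on one side, then $u$ is constant (Bombieri, De Giorgi, and Miranda \cite{BDM}). More generally, when $m=1$, every positive harmonic function on $\Sigma_u$ is constant (Bombieri and Giusti \cite{BG}).
\medskip
\item If $n=2$ and $m$ is arbitrary, then $\Sigma_u$ is conformally equivalent to $\C$ (Osserman \cite[Theorem 5.1]{Osserman}). Again, every positive harmonic function on $\Sigma_u$ is constant.
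\medskip
\item For arbitrary $n$ and $m$, Wang \cite{Wang} proved a Liouville theorem for area-decreasing maps with positive components. Ding, Jost, and Xin \cite{DJX} showed that $u$ is affine if it has bounded $2$-dilation, one component has a linear upper bound, and the others have sublinear upper bounds.
\end{itemize}

Recall that $\Sigma_u$ is minimal if and only if $u$ solves the minimal surface system
\[
 \sum_{i,j=1}^n \mathrm g^{ij}\,\partial_i\partial_j u=0,\qquad \mathrm g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju ,
\]
and that the affine functions on $\R^{n+m}$ are then harmonic on $\Sigma_u$. Hence, if $m=1$ or $n=2$, an entire minimal graph that is contained in a half-space lies in a hyperplane. To our knowledge, it has remained undecided whether this half-space theorem holds for entire minimal graphs in general. Our main result shows that it does not, even for slabs and for solutions of linear growth.

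\begin{theorem}\label{th:main}
Let $n\ge3$ and $m\ge4$. There are a smooth solution $u\colon\R^n\to\R^m$ of the minimal surface system and numbers $C,k>0$ with the following properties.
\begin{enumerate}[\rm (i)]
\item The components $u_4,\ldots,u_m$ are bounded.
\smallskip
\item $\Sigma_u$ lies in no affine hyperplane. In particular, no component of $u$ is constant.
\smallskip
\item $|u(x)|\le C(1+|x|)$ for all $x\in\R^n$.
\smallskip
\item $|du(x)|\le C(1+|x|)^k$ for all $x\in\R^n$. In particular, $\Sigma_u$ has polynomial volume growth.
\end{enumerate}
\end{theorem}

By Osserman's theorem, the dimension cannot be lowered. We do not know whether there are such examples in codimension two or three.

Minimal submanifolds in slabs have a long history. Jorge and Xavier \cite{JX} found a complete nonflat minimal disc between two parallel planes in $\R^3$, and M\o ller \cite{Moller} has recently constructed complete bounded minimal hypersurfaces of every dimension $n\geq3$. These examples are not proper. The catenoids of dimension $n\ge3$ are properly embedded in slabs, but they owe their bounded harmonic functions to having two ends. An entire graph is properly embedded and contractible, and it has one end. On the side of rigidity, Colding and Minicozzi have proved that a proper minimal $n$-dimensional submanifold has Euclidean volume growth if its distance from an $n$-plane grows at most like a power less than one of the radius \cite{CMconfined}. They have also proved a Liouville theorem for proper minimal discs of quadratic area growth in any codimension \cite{CMLiouville}.

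Theorem \ref{th:main} is proved in Sections \ref{sec:disc}--\ref{sec:proof}. We look for a graph over $\R^3$ that is invariant under screw motions. By the reduction of Hsiang and Lawson \cite{HL}, this amounts to finding a minimal disc in $\C\times\R^m$, for a certain Riemannian metric, that projects diffeomorphically onto $\C$. Three of its coordinates are modelled on a lacunary minimal disc in $\R^3$ (Section \ref{sec:disc}). Their oscillation drives the modulus of the $\C$-component monotonically to infinity while the conformal type stays hyperbolic, which leaves room for further coordinates that are bounded. The argument of the $\C$-component is controlled by barriers (Section \ref{sec:angle}). The equations are then solved on the whole disc by a single application of a fixed point theorem (Section \ref{sec:system}).

Several of these tools come from earlier work. Lacunary series were used as Weierstrass data by Brito \cite{Brito}, and pairs of lacunary series of prescribed joint growth go back to Ramey and Ullrich \cite{RU}. Prescribing some coordinates and letting the others restore conformality is a device from the theory of complete minimal surfaces; see Alarc\'on, Fern\'andez, and L\'opez \cite{AFL}. The closest work in method is \cite{Moller}, which also combines a reduction to two variables with high-frequency spinor data and weighted solution operators for $\bar\partial$.

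The bounded harmonic functions on our graphs are not limited to coordinate functions. The next result is proved in Section \ref{sec:harmonic}.

\begin{theorem}\label{th:harmonic}
The solution $u$ in Theorem \ref{th:main} can be chosen so that the space of bounded harmonic functions on $\Sigma_u$ has infinite dimension.
\end{theorem}

This cannot happen on a minimal submanifold of Euclidean volume growth \cite{CMWeyl}. Finally, Theorem \ref{th:main} rules out a Harnack inequality for a positive component of a solution, even with a constant that depends on the supremum norm of the whole solution.

\begin{corollary}
There is a uniformly bounded sequence of smooth solutions $u^j$ of the minimal surface system on the unit ball of $\R^3$, with values in $\R^4$, such that $u^j_4>0$ and
\[
 u^j_4(0)\Big/\inf_{|x|\le1/2}u^j_4(x)\longrightarrow\infty .
\]
\end{corollary}

\begin{proof}
Take $u\colon\R^3\to\R^4$ as in Theorem \ref{th:main} and add a constant to $u_4$ so that its infimum is $0$. Then $u_4>0$ by the strong maximum principle. The maps $u^j(x)=u(jx)/j$ are uniformly bounded on the unit ball by (iii), and the quotient in question equals $u_4(0)/\inf_{|x|\le j/2}u_4$.
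\end{proof}

\section{A lacunary minimal disc}\label{sec:disc}

\noindent
This section provides the model that we shall perturb. Let $\D$ be the unit disc and $\D^*=\D\setminus\{0\}$. We write
\[
 z=e^{s+i\varphi},\qquad \eta(z)=1-|z|^2 .
\]
Variables as subscripts denote partial derivatives, so $v_s-iv_\varphi=2zv_z$. The dot denotes the complex bilinear product on $\C^m$. For $\sigma>0$, let $X_\sigma$ and $Y_\sigma$ be the Banach spaces of continuous functions on $\D^*$, scalar or vector valued, with the norms
\[
 \|g\|_{X_\sigma}=\sup|z|^{1/2}\eta^\sigma|g|,\qquad
 \|g\|_{Y_\sigma}=\sup|z|^{3/2}\eta^\sigma|g| .
\]
Note that $X_\sigma\subset Y_\sigma$ and $X_1\cdot X_1\subset Y_2$. We call a bounded operator between such spaces \emph{tame} if its restrictions to bounded sets are continuous for the topology of locally uniform convergence on $\D^*$. Set $g^*(z)=\overline{g(\bar z)}$. We call $g\colon\D^*\to\C^m$ \emph{symmetric} if $g$ is even, $g_2^*=-g_2$, and $g_j^*=g_j$ for $j\ne2$. A scalar function $g$ is symmetric if it is even and $g^*=g$.

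We shall use the following observation several times.
\begin{itemize}
\item[$(\star)$] Let $h$ be continuous on $\D^*$, with $h=O(|z|^{-1/2})$ at $0$, and suppose that the distribution $h_{\bar z}$ is real. Then $h=v_z$ for a unique real function $v\in C^1(\D^*)$ that tends to $0$ at the origin. If $h$ is odd and $h^*=h$, then $v$ is symmetric.
\end{itemize}
Indeed, the form $2\Re(h\,dz)$ is closed, and the bound at $0$ shows that its period vanishes and that its primitive has a limit at $0$. The last assertion follows from uniqueness.

\begin{lemma}\label{lem:disc}
For every $\delta>0$, there are a symmetric holomorphic map $f\colon\D\to\C^3$, a smooth symmetric function $U\colon\D^*\to\R$, and numbers $c,C>0$ with the following properties.
\begin{enumerate}[\rm (a)]
\item $f\cdot f=0$ and $c\le\eta|f|\le C$.
\smallskip
\item $\limsup_{|z|\to1}\eta\,|a\cdot f|\ge c|a|$ for all $a\in\R^3$.
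\smallskip
\item $U_{z\bar z}=\frac12|f|^2$ and $U_z\in X_1$.
\smallskip
\item If $v\in C^1(\D^*)$ is real and $\|v_z\|_{X_1}\le c$, then $S=\log|z|+U+v$ satisfies
\[
 c/\eta\le S_s\le C/\eta,\qquad |S_\varphi|\le\delta e^{s/2}S_s .
\]
\item There is a tame linear operator $\Dc$ from the holomorphic functions in $X_2$ to the holomorphic $\C^3$-valued maps in $X_1$ such that $f\cdot\Dc p=p$ for all $p$. If $p$ is symmetric, so is $\Dc p$.
\end{enumerate}
\end{lemma}

Property (d) is what will make our submanifold a graph, and (e) will be used to achieve conformality. The proof relies on the operators
\begin{align*}
 Tg(z)&=\frac1\pi\int_\D\frac{g(\zeta)}{z-\zeta}\,\frac{\eta(\zeta)^3}{(1-z\bar\zeta)^3}\,dA(\zeta),\\
 Pg(z)&=\frac3\pi\int_\D g(\zeta)\,\frac{\eta(\zeta)^2}{(1-z\bar\zeta)^4}\,dA(\zeta),
\end{align*}
which are of the kind studied by Berndtsson and Andersson \cite{BA}.

\begin{lemma}\label{lem:operators}
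Let $0<\sigma\le2$.
\begin{enumerate}[\rm (a)]
\item $T\colon Y_{\sigma+1}\to X_\sigma$ is tame and $(Tg)_{\bar z}=g$ on $\D^*$. The image of a bounded set is locally uniformly H\"older continuous on $\D^*$.
\smallskip
\item $P\colon Y_2\to X_2$ is tame and its values are holomorphic.
\smallskip
\item If $g\in X_2\cap C^1(\D^*)$ and $g_{\bar z}\in Y_3$, then $g=Pg+Tg_{\bar z}$. In particular, $P^2=P$.
\smallskip
\item $P$ preserves parity, $T$ reverses it, and both commute with $g\mapsto g^*$.
\end{enumerate}
\end{lemma}

The proof of Lemma \ref{lem:operators} is given at the end of the section.

\begin{proof}[Proof of Lemma \ref{lem:disc} assuming Lemma \ref{lem:operators}]
Let $M>18$ be a number that will be chosen in terms of $\delta$, and let $q\ge e^{4M}$ be an odd integer. Set $r=|z|$, $n_j=q^j-1$ for $j\ge0$, and
\[
 A=\sum_{j\ \rm even}q^{j/2}z^{n_j},\quad B=\sum_{j\ \rm odd}q^{j/2}z^{n_j},\quad
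 f=\big(A^2-B^2,\ i(A^2+B^2),\ 2AB\big).
\]
Then $A$, $B$, and $f$ are symmetric, $f\cdot f=0$, and $|f|^2=2H^2$, where $H=|A|^2+|B|^2$. We compare $H$ with the radial function $G=\sum_{j\ge0}q^jr^{2n_j}$. For $j\ge1$ we have $q^jr^{n_j}\le\frac32\sum_{q^{j-1}\le l<q^j}r^l$. Hence
\[
 G\le\sum_{j\ge0}q^jr^{n_j}\le\frac3\eta,\qquad
 |H-G|\le2\sum_{j\ge2}q^{j/2}r^{n_j}\,\frac{q^{j/2}}{q-1}\le\frac9{q\eta},
\]
and consequently
\begin{equation}\label{eq:HG}
 H\le\frac6\eta,\qquad |H^2-G^2|\le\frac{81}{q\eta^2}.
\end{equation}
Let $U^0$ be a smooth radial function on $\D$ with $U^0_{z\bar z}=G^2$, so
\[
 0\le U^0_s=4\int_0^rG(x)^2x\,dx\le 18r^2/\eta .
\]
The errors above are of order $1/q$. The following claim says that the main terms are larger.

\begin{claim}\label{cl:lower}
Both $\eta G$ and $\eta(1+U^0_s)$ are at least $M/(2q)$ on $\D$.
\end{claim}

\begin{proof}
Since $G\ge1$, this is clear where $\eta\ge M/q$. Suppose that $\eta<M/q$, and note that $M/q\le1/8$. Choose $j\ge1$ such that $x:=q^j\eta\in[M/q,M)$. Keeping only the $j$-th term of $G$ and using $r^2=1-\eta\ge e^{-2\eta}$, we get
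\[
 \eta G\ge xe^{-2x},\qquad
 \eta U^0_s\ge\frac{4\eta q^{2j}r^{4q^j-2}}{4q^j-2}\ge xe^{-4x}.
\]
The minimum of $xe^{-4x}$ on $[M/q,M]$ is attained at an endpoint. The values there are at least $e^{-1/2}M/q$ and $M/q$, respectively.
\end{proof}

The claim gives $\eta H\ge(M/2-9)/q>0$, and (a) follows. By $(\star)$, there is a real symmetric function $U^1$ with $U^1_z=T(H^2-G^2)$. By \eqref{eq:HG}, $\|U^1_z\|_{X_1}\le C_0/q$, where $C_0$ is an absolute constant. Thus $U=U^0+U^1$ satisfies (c). If $\|v_z\|_{X_1}\le1/q$, then Claim \ref{cl:lower} shows that $S=s+U+v$ satisfies
\[
 S_s\ge\frac{M/2-2C_0-2}{q\eta},\qquad |S_\varphi|\le\frac{(2C_0+2)e^{s/2}}{q\eta},
\]
and $\eta S_s$ is bounded. We obtain (d) by taking $M/2\ge(2C_0+2)(1+1/\delta)$. From now on, $M$ and $q$ are fixed.

The left side of (b) is a seminorm on $\R^3$, so it is enough to show that it vanishes only for $a=0$. If it vanishes, then by the Cauchy estimates on the circle of radius $1-1/l$, the $l$-th Taylor coefficient of $a\cdot f$ is $o(l)$. The numbers $n_j+n_{j'}$, $j\le j'$, are distinct. So for even $j$, the coefficients of $z^{2n_j}$ and $z^{n_j+n_{j+1}}$ are $(a_1+ia_2)q^j$ and $2a_3q^{j+1/2}$. Hence $a=0$.

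For (e), we use H\"ormander's division argument \cite{Hormander}. Set $W=AB'-A'B$. By \eqref{eq:HG} and the Cauchy estimates, $W=O(\eta^{-2})$, so $W/H^2$ is bounded. Let $p\in X_\sigma$ be holomorphic, where $\sigma\in\{2,\frac32\}$, and define
\[
 \omega=T\big(p\overline W/H^2\big)\in X_{\sigma-1},\qquad
 p_1=\frac{p\bar A}H+B\omega,\qquad p_2=\frac{p\bar B}H-A\omega .
\]
Then $p_1,p_2\in X_{\sigma-1/2}$ and $Ap_1+Bp_2=p$. The functions $p_1$ and $p_2$ are holomorphic because
\[
 (\bar A/H)_{\bar z}=-B\overline W/H^2,\qquad (\bar B/H)_{\bar z}=A\overline W/H^2 .
\]
They depend linearly and tamely on $p$. Since $W$ is odd and $W^*=W$, they are symmetric if $p$ is. Starting from $p\in X_2$ and dividing twice, we get holomorphic functions $p_{jl}\in X_1$ with $p=A^2p_{11}+AB(p_{12}+p_{21})+B^2p_{22}$. Then
\[
 \Dc p=\tfrac12\big(p_{11}-p_{22},\ -i(p_{11}+p_{22}),\ p_{12}+p_{21}\big)
\]
is as required.
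\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:operators}]
For $z,\zeta\in\D$ we have
\[
 |1-z\bar\zeta|\ge\max\{|z-\zeta|,\ \eta(z)/2,\ \eta(\zeta)/2\}.
\]
Let $\|g\|_{Y_{\sigma+1}}\le1$. The contribution of $\{|\zeta|<\frac12\}$ to $|Tg(z)|$ is at most a constant times
\[
 \int_\C|\zeta|^{-3/2}|z-\zeta|^{-1}\,dA(\zeta)=C|z|^{-1/2}.
\]
Since $\sigma\le2$, the contribution of the rest of $\D$ is at most a constant times
\[
 \int_\D\frac{dA(\zeta)}{|z-\zeta|\,|1-z\bar\zeta|^{1+\sigma}}
 \le2\pi\int_0^\infty\frac{dx}{\max\{x,\eta(z)/2\}^{1+\sigma}}=C_\sigma\,\eta(z)^{-\sigma}.
\]
So $T$ is bounded. The same splitting gives $|Pg|\le C\eta^{-2}\|g\|_{Y_2}$, and $Pg$ is clearly holomorphic. The kernel of $T$ differs from the Cauchy kernel by a function that is holomorphic in $z$. Hence, on a disc that is relatively compact in $\D^*$, the function $Tg$ is the sum of a holomorphic function and the Cauchy transform of the restriction of $g$ to that disc. This gives $(Tg)_{\bar z}=g$ and the H\"older bounds. Tameness follows from dominated convergence and equicontinuity. This proves (a) and (b).

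For (c), apply the Cauchy--Pompeiu formula to $\zeta\mapsto g(\zeta)\eta(\zeta)^3(1-z\bar\zeta)^{-3}$ on annuli exhausting $\D^*$. The boundary integrals tend to $0$, and
\[
 \frac{\partial}{\partial\bar\zeta}\,\frac{\eta(\zeta)}{1-z\bar\zeta}=\frac{z-\zeta}{(1-z\bar\zeta)^2}.
\]
Finally, (d) follows from the substitutions $\zeta\mapsto-\zeta$ and $\zeta\mapsto\bar\zeta$.
\end{proof}

\section{Controlling the angle}\label{sec:angle}

\noindent
The angular coordinate of our surface will solve a linear equation whose drift is not integrable at the unit circle. We show here that it nevertheless stays close to $\varphi$ in the $C^1$ sense, provided that the drift is almost radial and points outwards. We identify $\D^*$ with the cylinder $(-\infty,0)\times\R/2\pi\Z$. The symbols $\nabla$ and $\Delta$ refer to the coordinates $(s,\varphi)$.

\begin{lemma}\label{lem:angle}
There is an absolute constant $C_1\ge1$ such that the following holds. Let $0<\delta\le1$, and let $\beta=(\beta_1,\beta_2)$ be a continuous vector field on the cylinder, $\pi$-periodic in $\varphi$, with $\beta_1$ even and $\beta_2$ odd in $\varphi$. Suppose that
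\begin{equation}\label{eq:beta}
 |\beta_2|\le\delta e^{s/2}\beta_1,\qquad|\beta|\le\frac1{8\eta}.
\end{equation}
Then the equation
\[
 \Lc\tau:=\Delta\tau+\beta\cdot\nabla\tau=-\beta_2
\]
has a unique solution $\tau\in W^{2,4}_{\rm loc}$ that tends to $0$ at both ends of the cylinder. It is $\pi$-periodic and odd in $\varphi$, and
\begin{equation}\label{eq:tau}
 |\nabla\tau|\le C_1\delta e^{s/2}.
\end{equation}
The map $\beta\mapsto\tau$ is continuous from $C^0_{\rm loc}$ to $C^1_{\rm loc}$.
\end{lemma}

\begin{proof}
We use the maximum principle, the interior $W^{2,p}$ estimate, and the solvability of the Dirichlet problem for strong solutions \cite[Theorems 9.1, 9.11, and 9.15]{GT}. Uniqueness follows from the maximum principle. For $j\ge2$, let $\tau_j$ be the solution on $\{-j<s<-1/j\}$ with zero boundary values. By uniqueness, $\tau_j$ is $\pi$-periodic and odd in $\varphi$, so it vanishes for $\varphi\in\frac\pi2\Z$. The positive function $\psi_1=2\delta(1-e^{s/2})$ satisfies
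\[
 \Lc\psi_1=-\delta e^{s/2}\big(\tfrac12+\beta_1\big)\le-|\beta_2| ,
\]
so $|\tau_j|\le\psi_1$.

On the rectangle $\{-j\le s\le-1,\ 0\le\varphi\le\pi/2\}$ we have $|\beta|\le1/4$. There, the function $\psi_2=2\delta e^{s/2}\cos(\varphi-\pi/4)$ is positive and
\[
 \Lc\psi_2\le2\delta e^{s/2}\Big(-\frac3{4\sqrt2}+\frac14\Big)\le-\frac\delta2e^{s/2}\le-|\beta_2| .
\]
Moreover, $\psi_2\ge\psi_1$ on the side $s=-1$, and $\tau_j=0$ on the other three sides. Hence $|\tau_j|\le\psi_2$ on the rectangle. By the symmetries of $\tau_j$, the two barriers give
\begin{equation}\label{eq:barrier}
 |\tau_j|\le2\delta\min\{|s|,e^{s/2}\}
\end{equation}
on the whole domain of $\tau_j$. By the interior estimate, a subsequence converges to a solution $\tau$, which has the same symmetries and satisfies \eqref{eq:barrier}.

On the disc of radius $\varrho=\frac12\min\{|s|,1\}$ centred at $(s,\varphi)$, we have
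\[
 \varrho|\beta|\le C,\qquad \varrho|\beta_2|\le C\delta e^{s/2},\qquad \varrho^{-1}|\tau|\le C\delta e^{s/2},
\]
with an absolute constant $C$. Rescaling to the unit disc and using the interior estimate and the embedding $W^{2,4}\subset C^{1,1/2}$, we obtain \eqref{eq:tau}. The same estimate shows that the solutions for all admissible $\beta$ form a bounded set in $W^{2,4}_{\rm loc}$, which is relatively compact in $C^1_{\rm loc}$. Continuity therefore follows from \eqref{eq:barrier} and uniqueness.
\end{proof}

\section{Solving the reduced system}\label{sec:system}

\noindent
Write $\R^{3+m}=\C\times\R\times\R^m$, with coordinates $(x',x_3,y)$. The screw motions
\[
 (x',x_3,y)\mapsto(e^{ih}x',x_3+h,y),\qquad h\in\R,
\]
act freely and properly. The quotient map is
\[
 \Pi\colon\R^{3+m}\to\C\times\R^m,\qquad \Pi(x',x_3,y)=(b,y),\quad b=e^{-ix_3}x' .
\]
If $b=\rho e^{i\theta}$, then the Killing field of the action has length $V=\sqrt{1+\rho^2}$. The quotient metric, which is smooth on all of $\C\times\R^m$, is $d\rho^2+\rho^2V^{-2}d\theta^2+|dy|^2$. By Hsiang and Lawson \cite[Theorem 2]{HL}, the preimage under $\Pi$ of a surface is minimal if and only if the surface is minimal for the metric
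\[
 \hat{\mathrm g}=V\big(d\rho^2+\rho^2V^{-2}d\theta^2+|dy|^2\big).
\]
(Their theorem applies to the free circle action obtained by taking $x_3$ modulo $2\pi$.)

We introduce a radial coordinate $t$ that is adapted both to the axis and to infinity. Fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi(t)=1$ for $t\le1$ and $\chi(t)=0$ for $t\ge2$. Define $\rho=\rho(t)$ by
\[
 \rho'=\rho V^{-\chi},\qquad\rho(0)=1 .
\]
For $t\le0$ we have $(\log\rho)'\ge1/\sqrt2$, so $1-(\log\rho)'=O(\rho^2)$ is integrable at $-\infty$. For $t\ge2$ we have $\rho'=\rho$. Thus $\rho\colon\R\to(0,\infty)$ is a diffeomorphism, and $\rho$ is comparable to $e^t$. Now
\[
 \hat{\mathrm g}=E\,dt^2+F\,d\theta^2+V|dy|^2,\qquad E=\rho^2V^{1-2\chi},\quad F=\rho^2/V .
\]
Set $\lambda=V^{1-\chi/2}$, so that $1\le\lambda\le V$ and $E=V'\lambda^2$. The functions
\[
 \alpha=\frac{E'}E,\qquad\gamma=\frac{F'}F,\qquad\kappa=\frac FE,\qquad\nu=\frac{V'}V,\qquad\mu=\frac{\lambda'}\lambda+\frac\nu2
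\]
are smooth and bounded on $\R$. Moreover,
\begin{equation}\label{eq:coeff}
 \gamma=(2-\rho^2/V^2)V^{-\chi}>0\ \text{ on }\R,\qquad \kappa=1\ \text{ and }\ \alpha=\gamma\ \text{ for }t\le1 .
\end{equation}

A map $z\mapsto(t,\theta,y)$ is harmonic for $\hat{\mathrm g}$ if and only if
\begin{gather*}
 2t_{z\bar z}+\alpha|t_z|^2-\kappa\gamma|\theta_z|^2=\lambda^{-2}|y_z|^2,\\
 2\theta_{z\bar z}+\gamma(t_z\theta_{\bar z}+t_{\bar z}\theta_z)=0,\qquad
 2y_{z\bar z}+\nu(t_zy_{\bar z}+t_{\bar z}y_z)=0 .
\end{gather*}
With a parameter $\eps>0$, we substitute
\begin{equation}\label{eq:subst}
 t=\eps S,\qquad\theta=\eps\Theta,\qquad y_z=\sqrt\eps\,\lambda\Psi .
\end{equation}
From now on, all functions of $t$ are evaluated at $\eps S$. The equations become
\begin{align}
 2S_{z\bar z}&=|\Psi|^2-\eps\big(\alpha|S_z|^2-\kappa\gamma|\Theta_z|^2\big),\label{eq:S}\\
 \Delta\Theta&=-\eps\gamma\,\nabla S\cdot\nabla\Theta,\label{eq:Theta}\\
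 \Psi_{\bar z}&=-\eps\big(\mu S_{\bar z}\Psi+\tfrac12\nu S_z\overline\Psi\big).\label{eq:Psi}
\end{align}
Equation \eqref{eq:Psi} can be written as
\begin{equation}\label{eq:real}
 (\lambda\Psi)_{\bar z}=-\eps\nu\lambda\,\Re(S_{\bar z}\Psi),
\end{equation}
so it includes the integrability condition for $y$. The coefficient $Et_z^2+F\theta_z^2+Vy_z\cdot y_z$ of the Hopf differential equals $\eps V\lambda^2Q$, where
\[
 Q=\Psi\cdot\Psi+\eps\nu\big(S_z^2+\kappa\Theta_z^2\big).
\]
Thus the map is conformal if and only if $Q=0$. Since the Hopf differential of a harmonic map is holomorphic, \eqref{eq:S}--\eqref{eq:Psi} imply that $V\lambda^2Q$ is holomorphic, that is,
\begin{equation}\label{eq:Hopf}
 Q_{\bar z}=-2\eps\mu S_{\bar z}Q .
\end{equation}

Fix $\delta=1/(8C_1)$, with $C_1$ as in Lemma \ref{lem:angle}, and let $f$, $U$, and $\Dc$ be given by Lemma \ref{lem:disc} for this $\delta$. We view $\C^3$ as $\C^3\times\{0\}\subset\C^m$. To a function $S$ we associate the real linear operator
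\[
 \Kc\psi=-\eps\,T\big(\mu S_{\bar z}\psi+\tfrac12\nu S_z\bar\psi\big).
\]

\begin{lemma}\label{lem:system}
Let $m\ge4$. For every sufficiently small $\eps>0$, there are smooth maps $S,\tau\colon\D^*\to\R$ and $\Psi\colon\D^*\to\C^m$ such that $S$, $\Theta=\varphi+\tau$, and $\Psi$ satisfy \eqref{eq:S}--\eqref{eq:Psi} and $Q=0$. They have the following properties, where $c,C>0$ do not depend on $\eps$.
\begin{enumerate}[\rm (A)]
\item $S-\log|z|$ is bounded near $0$, $\ c/\eta\le S_s\le C/\eta$, and $|S_\varphi|\le S_s$.
\smallskip
\item $|\nabla\tau|\le1/4$.
\smallskip
\item $\|\Psi-f\|_{X_1}\le\eps^{2/3}$.
\smallskip
\item $\Kc$ has norm at most $1/2$ both on $X_1$ and on $X_{1/2}$, and
\[
 \Psi_j-\Kc\Psi_j=\eps z^{2(j-4)},\qquad j=4,\ldots,m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants are independent of $\eps$. Let $\mathcal C$ be the set of symmetric pairs $(v,g)$ in the Fr\'echet space $C^1(\D^*,\R)\times C^0(\D^*,\C^m)$ such that
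\[
 \lim_{z\to0}v(z)=0,\qquad\|v_z\|_{X_1}\le\eps^{1/3},\qquad\|g\|_{X_1}\le\eps^{2/3}.
\]
The first two conditions give $|v|\le C|z|^{1/2}$ for $|z|\le\frac12$, so $\mathcal C$ is closed. It is also convex and nonempty.

Given $(v,g)\in\mathcal C$, set
\[
 S=\log|z|+U+v,\qquad\Psi=f+g .
\]
For small $\eps$, Lemma \ref{lem:disc}(d) applies and yields (A). Since $\gamma$ is positive and bounded, it also shows that $\beta=\eps\gamma\nabla S$ satisfies the hypotheses of Lemma \ref{lem:angle} when $\eps$ is small. Let $\tau$ be the resulting function and set $\Theta=\varphi+\tau$. Then \eqref{eq:Theta} and (B) hold. By Lemma \ref{lem:disc}(c) and \eqref{eq:tau},
\begin{equation}\label{eq:principal}
 \Big\|S_z-\frac1{2z}\Big\|_{X_1}+\Big\|\Theta_z-\frac1{2iz}\Big\|_{X_1}\le C .
\end{equation}
In particular, $|S_z|\le C/(|z|\eta)$. Thus multiplication by $S_z$ or $S_{\bar z}$ is bounded from $X_\sigma$ to $Y_{\sigma+1}$, and $\Kc$ has norm at most $C\eps$ on $X_1$ and on $X_{1/2}$.

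Consider the functions
\[
 I_1=\alpha|S_z|^2-\kappa\gamma|\Theta_z|^2,\qquad I_2=\nu\big(S_z^2+\kappa\Theta_z^2\big).
\]
On $\{|z|\le\frac12\}$ we have $S\le C$, so $\eps S\le1$ there when $\eps$ is small. By \eqref{eq:coeff} and \eqref{eq:principal}, the terms of order $|z|^{-2}$ in $I_1$ and in $I_2$ cancel on this set. Therefore
\begin{equation}\label{eq:I}
 \|I_1\|_{Y_2}+\|I_2\|_{Y_2}\le C .
\end{equation}

Let $g^0=(0,0,0,1,z^2,\ldots,z^{2(m-4)})$. We define a new pair $(\hat v,\hat g)$ by
\begin{align*}
 g^1&=\eps g^0+\Kc\Psi, & Q^1&=2f\cdot g^1+g\cdot g+\eps I_2,\\
 \hat g&=g^1-\tfrac12\Dc PQ^1, & \hat v_z&=\tfrac12T\big(|\Psi|^2-|f|^2-\eps I_1\big).
\end{align*}
The last argument of $T$ is real, so $\hat v$ is determined by $(\star)$.

\begin{claim}\label{cl:fixed}
For small $\eps$, the map $(v,g)\mapsto(\hat v,\hat g)$ has a fixed point in $\mathcal C$.
\end{claim}

\begin{proof}
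The functions $S_z$ and $\Theta_z$ are odd, with $S_z^*=S_z$ and $\Theta_z^*=-\Theta_z$, and every real function of $S$ is symmetric. Hence $I_1$ and $I_2$ are symmetric. By Lemmas \ref{lem:operators}(d) and \ref{lem:disc}(e) and by $(\star)$, so are $g^1$, $Q^1$, $\hat g$, and $\hat v$. The bound on $\Kc$ and \eqref{eq:I} give, in turn,
\[
 \|g^1\|_{X_1}\le C\eps,\quad \|Q^1\|_{Y_2}\le C(\eps+\eps^{4/3}),\quad
 \|\hat g\|_{X_1}\le C\eps,\quad\|\hat v_z\|_{X_1}\le C\eps^{2/3}.
\]
So for small $\eps$, the map takes $\mathcal C$ into itself. It is continuous by the last assertion of Lemma \ref{lem:angle} and the tameness of $T$, $P$, and $\Dc$. Its image is relatively compact by the H\"older bounds in Lemma \ref{lem:operators}(a) and Montel's theorem. The Schauder--Tychonoff theorem provides a fixed point.
\end{proof}

Let $(v,g)$ be a fixed point. Then $\Psi-\Kc\Psi$ is holomorphic, which gives \eqref{eq:Psi}. Equation \eqref{eq:S} follows from the definition of $\hat v$ and Lemma \ref{lem:disc}(c). The functions $S_z$, $\Theta_z$, and $\Psi$ are locally H\"older continuous, so repeated application of the Schauder estimates to \eqref{eq:S}--\eqref{eq:Psi} shows that they are smooth. Properties (A)--(C) hold on all of $\mathcal C$. Property (D) holds because $f$ and $\Dc PQ^1$ take values in $\C^3\times\{0\}$. Only conformality remains to be checked.

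\begin{claim}\label{cl:conformal}
For small $\eps$, we have $Q=0$ at every fixed point.
\end{claim}

\begin{proof}
Since $f\cdot f=0$ and $g=\hat g$,
\[
 Q=2f\cdot g+g\cdot g+\eps I_2=Q^1-f\cdot\Dc PQ^1=Q^1-PQ^1 .
\]
Hence $Q\in Y_2$ is even and $PQ=0$. The holomorphic function $V\lambda^2Q$ on $\D^*$ is even and is $O(|z|^{-3/2})$ at the origin, so its singularity there is removable. Thus $Q$ is bounded near $0$, and $Q\in X_2$. By \eqref{eq:Hopf}, $\|Q_{\bar z}\|_{Y_3}\le C\eps\|Q\|_{X_2}$. Lemma \ref{lem:operators}(c) now gives
\[
 \|Q\|_{X_2}=\|TQ_{\bar z}\|_{X_2}\le C\eps\|Q\|_{X_2},
\]
and $Q=0$ as soon as $C\eps<1$.
\end{proof}

This completes the proof of Lemma \ref{lem:system}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\noindent
It suffices to treat $n=3$, since a solution on $\R^3$ can be viewed as a solution on $\R^n$ that does not depend on the remaining variables.

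Let $N\ge2$ be a large integer, and let $S$, $\tau$, and $\Psi$ be given by Lemma \ref{lem:system} with $\eps=1/N$. On $\{|z|\ge\frac12\}$, the function $\eta$ is comparable to $|s|$. Integrating (A) and recalling that $\rho$ is comparable to $e^{\eps S}$, we find numbers $c_2,C_2>0$, independent of $N$, such that
\begin{equation}\label{eq:rho}
 C_N^{-1}\eta^{-c_2\eps}\le\rho\le C_N\eta^{-C_2\eps}\qquad\text{for }|z|\ge\tfrac12 .
\end{equation}
We fix $N$ so large that $C_2\eps\le1/4$ and that $\eps^{2/3}$ is smaller than the constant $c$ in Lemma \ref{lem:disc}(b). Constants may now depend on $N$.

By \eqref{eq:real} and $(\star)$, there is a map $y\colon\D^*\to\R^m$ with $y_z=\sqrt\eps\,\lambda\Psi$. The angle $\theta=\eps\Theta$ becomes well defined modulo $2\pi$ on the covering $z=\xi^N$. Thus
\[
 \Phi(\xi)=\big(b(\xi),y(\xi^N)\big),\qquad
 b(\xi)=\rho\big(\eps S(\xi^N)\big)\,\frac\xi{|\xi|}\,e^{i\eps\tau(\xi^N)},
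\]
defines a conformal harmonic map $\Phi\colon\D^*\to(\C\times\R^m,\hat{\mathrm g})$.

\begin{claim}\label{cl:graph}
The map $\Phi$ extends smoothly to $\D$, and $b\colon\D\to\C$ is a diffeomorphism.
\end{claim}

\begin{proof}
The Jacobian matrix of $(t,\theta)$ with respect to $(\log|\xi|,\arg\xi)$ is
\[
 J=\begin{pmatrix}S_s&S_\varphi\\ \tau_s&1+\tau_\varphi\end{pmatrix}.
\]
By (A) and (B), $\det J\ge S_s/2>0$. By (A), $S\to-\infty$ as $z\to0$ and $S\to+\infty$ as $|z|\to1$. Hence $b\colon\D^*\to\C\setminus\{0\}$ is a proper local diffeomorphism, and so a covering map. It has winding number one, so it is a diffeomorphism.

Near $\xi=0$, property (A) shows that $|b|$ is comparable to $|\xi|$ and that $J$ is bounded. Since $\rho'\le\rho$, the differential of $b$ is bounded there. The differential of $y(\xi^N)$ is $O(|\xi|^{N/2-1})$. Thus $\Phi$ extends to a map that is Lipschitz near $0$. The harmonic map equation, written in the Cartesian coordinates of $\C\times\R^m$, then holds across $0$ in the sense of distributions, with a bounded right side. By elliptic regularity, $\Phi$ is smooth. Finally, $db(0)$ is invertible because $|b|\ge c|\xi|$ near $0$.
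\end{proof}

It follows that $\Phi(\D)$ is a minimal surface for $\hat{\mathrm g}$ and is the graph of a smooth map $\Upsilon\colon\C\to\R^m$. Its preimage under $\Pi$ is the graph of
\[
 u\colon\R^3\to\R^m,\qquad u(x',x_3)=\Upsilon(e^{-ix_3}x').
\]
Therefore $u$ is an entire solution of the minimal surface system. We verify (i)--(iv).

\smallskip
\noindent\emph{Property} (i). Let $j\ge4$. By (C) and (D),
\[
 \Psi_j=\eps\sum_{l\ge0}\Kc^l\big(z^{2(j-4)}\big)
\]
in $X_1$. The series also converges in $X_{1/2}$, so $\Psi_j\in X_{1/2}$. By \eqref{eq:rho}, $\lambda\le V\le C\eta^{-1/4}$ on $\D^*$. Hence
\begin{equation}\label{eq:bounded}
 |\lambda\psi|\le C\|\psi\|_{X_{1/2}}\,|z|^{-1/2}\eta^{-3/4}\qquad\text{for all }\psi\in X_{1/2}.
\end{equation}
The right side is integrable along radii. Thus $y_j$ is bounded, and so is $u_j$.

\smallskip
\noindent\emph{Property} (ii). Suppose that $\ell(x)+a\cdot u(x)$ is constant, where $\ell$ is linear and $a=(a',a'')\in\R^3\times\R^{m-3}$. Since $u$ is constant on the orbits of the screw motions, so is $\ell$, and hence $\ell=0$. Thus $a\cdot\Psi=0$. For $j\ge4$ we have $\Psi_j\in X_{1/2}$, so $\eta\Psi_j\to0$ as $|z|\to1$. Together with (C), this gives
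\[
 \limsup_{|z|\to1}\eta\,|a'\cdot f|\le\eps^{2/3}|a'| .
\]
By Lemma \ref{lem:disc}(b) and the choice of $N$, we get $a'=0$. Applying the real linear operator $\mathrm{id}-\Kc$ to $a\cdot\Psi=0$, we obtain $\sum_{j\ge4}a_jz^{2(j-4)}=0$ from (D). So $a=0$.

\smallskip
\noindent\emph{Property} (iii). Choose $r_0\in(\frac12,1)$ such that $\eps S\ge2$ for $|z|\ge r_0$. There we have $\lambda=V\le2\rho$ and $\rho'=\rho$. By (A) and (C),
\begin{equation}\label{eq:growth}
 |\nabla y|\le C\rho/\eta,\qquad \rho_s=\eps\rho S_s\ge c\rho/\eta\qquad\text{for }|z|\ge r_0 .
\end{equation}
Hence $|y_s|\le C\rho_s$ on this annulus. Since $y$ is bounded on $\{|z|\le r_0\}$, integration along radii gives $|y|\le C(1+\rho)$. This means that $|u(x)|\le C(1+|x'|)$.

\smallskip
\noindent\emph{Property} (iv). The entries of $J$ are bounded by $CS_s$ and $\det J\ge S_s/2$, so $J^{-1}$ is bounded. For $|z|\ge r_0$, it follows from \eqref{eq:growth} that the derivatives of $\Upsilon$ with respect to $t$ and $\theta$ are bounded by $C\rho/\eta$. By \eqref{eq:rho},
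\[
 |d\Upsilon|\le C/\eta\le C\rho^{N/c_2}
\]
outside a compact subset of $\C$. Since $|du|\le C(1+\rho)|d\Upsilon|$, we obtain (iv) with $k=1+N/c_2$. Theorem \ref{th:main} is proved.

\section{Bounded harmonic functions}\label{sec:harmonic}

\noindent
In this last section we prove Theorem \ref{th:harmonic}. The graph over $\R^n$ is the Riemannian product of the graph over $\R^3$ with $\R^{n-3}$, so we may again assume that $n=3$. We keep the notation of Section \ref{sec:proof}.

The map $\Pi\colon\Sigma_u\to\Phi(\D)$ is a Riemannian submersion for the quotient metric. The volume element of $\Sigma_u$ is $V\,dx_3$ times the area element of the quotient. Hence a smooth function $w$ on $\Phi(\D)\cong\D$ lifts to a harmonic function on $\Sigma_u$ if and only if
\begin{equation}\label{eq:div}
 \operatorname{div}(V\operatorname{grad}w)=0 .
\end{equation}
This equation is conformally invariant, so it may be checked in the coordinate $\xi$ and, away from the origin, in the coordinate $z$.

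Let $p$ be any polynomial in $z$. By (D), there is a unique $\psi\in X_{1/2}$ with $\psi-\Kc\psi=p$. It is a smooth solution on $\D^*$ of the scalar versions of \eqref{eq:Psi} and \eqref{eq:real}. By $(\star)$, there is a unique real function $w^p$ with $w^p_z=\lambda\psi$ that tends to $0$ at the origin. For this function, \eqref{eq:real} is precisely \eqref{eq:div}. By \eqref{eq:bounded}, $w^p$ is bounded and $\xi\mapsto w^p(\xi^N)$ is Lipschitz near $0$. The latter function therefore solves \eqref{eq:div} weakly across the origin. Since $V=\sqrt{1+|b|^2}$ is smooth in $\xi$, it is a smooth solution on $\D$, and it lifts to a bounded harmonic function on $\Sigma_u$.

The map $p\mapsto w^p$ is real linear. It is injective because $p=(\mathrm{id}-\Kc)(w^p_z/\lambda)$. This proves Theorem \ref{th:harmonic}.

\end{document}
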